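\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[british]{babel}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\eps}{\epsilon}
\newcommand{\whp}{\textbf{whp}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\inn}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\ip}{ip}
\DeclareMathOperator{\hole}{hole}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\gain}{gain}
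\DeclareMathOperator{\odd}{odd}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title{The longest induced path in supercritical random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that there is a continuous function $f$ such that, with high probability, the longest induced path and the longest induced cycle of $G(n,d/n)$ both have length $(1+o(1))f(d)n$. This holds for every fixed $d>1$, and more generally whenever $(d-1)n^{1/3}\to\infty$ and $d=o(n)$. The theorem of Dragani\'c, Glock and Krivelevich, which improved an earlier bound of Glock, gives these lengths asymptotically only when $d\to\infty$. For fixed $d>1$ we also find induced cycles of all lengths from $\omega(1)$ to $(f(d)-o(1))n$.
\end{abstract}

\section{Introduction}

We write $G(n,p)$ for the random graph on $n$ vertices in which the pairs are edges independently with probability~$p$, and we set $d=np$. This paper is about the largest order $\ip(G)$ of an induced path, and the largest order $\hole(G)$ of an induced cycle (a \emph{hole}), in $G=G(n,p)$.

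The subject goes back to a conjecture of Erd\H{o}s and Palka~\cite{EP} that for each fixed $d>1$, with high probability (\whp) there is an induced tree of linear order. Frieze and Jackson~\cite{FJ} found holes of linear order for large~$d$. \L{}uczak~\cite{L93} and Suen~\cite{Suen} independently obtained induced paths of linear order for all $d>1$, and for large $d$ their bound is $(1-\eps)\frac nd\log d$, half of the first moment bound. Answering a question of Fernandez de la Vega~\cite{FdlV}, Glock~\cite{Glock} raised the constant from $1$ to $3/2$. Dragani\'c, Glock and Krivelevich~\cite{DGK} then proved that \whp
\begin{equation}\label{eq:DGK}
\ip(G),\ \hole(G)=(2\pm\eps)\frac nd\log d\qquad\text{if } d_0(\eps)\le d=o(n).
\end{equation}
Sharper results are available for $d\ge n^{1/2}\log^2n$, see~\cite{DS}. For $d$ close to~$1$, the longest induced path has order $\Theta((d-1)^2n)$ by~\cite{DGK2}, and further algorithmic lower bounds appear in~\cite{EFMN}.

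For each fixed $d$, these results leave a constant factor between the lower and the upper bound, and they do not show that $\ip(G)/n$ converges. For cycles that need not be induced, convergence was conjectured by Erd\H{o}s. It was proved by Anastos and Frieze~\cite{AF} for large $d$, by Anastos~\cite{Ana} for $d\ge20$, and very recently by Bai, Wu and Yan~\cite{BWY} for all~$d$.

\subsection{Long induced paths and holes}

Our main result needs no assumption that $d$ is large. It gives matching upper and lower bounds in the whole sparse supercritical range, starting just above the critical window.

\begin{theorem}\label{thm:main}
There is a continuous function $f\colon(1,\infty)\to(0,1]$ with the following property. If $d=np$ satisfies $(d-1)n^{1/3}\to\infty$ and $d=o(n)$, then for every $\eps>0$, \whp{} $G=G(n,p)$ satisfies
$$\ip(G),\ \hole(G)=(1\pm\eps)f(d)n.$$
Moreover, $f(d)\sim\frac{2\log d}{d}$ as $d\to\infty$, and $f(d)\sim c_*(d-1)^2$ as $d\to1$, for some constant $c_*>0$.
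\end{theorem}

The case $d\to\infty$ is deduced from~\eqref{eq:DGK}, so our work concerns bounded~$d$. The function $f$ is defined by a limit in~\eqref{eq:f}, and we do not obtain a closed formula for it. For fixed $d$ we can also prescribe the length of the hole.

\begin{theorem}\label{thm:lengths}
Let $d>1$ and $\eps>0$ be fixed and let $\omega=\omega(n)\to\infty$. Then \whp{} $G(n,d/n)$ has a hole of every length between $\omega$ and $(f(d)-\eps)n$.
\end{theorem}

The upper end is optimal by Theorem~\ref{thm:main}. So is the lower end, because any fixed cycle length is missing with probability bounded away from zero.

As in~\cite{Glock,DGK}, we find an induced linear forest with long components and join them using reserved vertices. For fixed $d$, this plan meets two obstacles. First, the moment calculations of~\cite{Glock,DGK} do not locate the largest such forest to within $o(n)$ vertices, so we need another reason for its order to converge. Second, reserving vertices might be expensive. Removing $\delta n$ random vertices cuts an optimal path into pieces of length about $1/\delta$, whereas the connecting argument with $\delta n$ reserved vertices needs pieces that are much longer. One must therefore exclude a jump in the answer as a function of~$d$. The next two lemmas deal with these obstacles.

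\subsection{Induced forests with few components}

Let $c(F)$ be the number of components of~$F$. For $K\ge1$, define
$$\psi_K(G)=\max\{|F|-Kc(F)\,:\,F\text{ is an induced linear forest in }G\}.$$
The empty forest is allowed, so an optimal $F$ has at most $|G|/K$ components. A similar penalty is used for non-induced cycles in~\cite{BWY}. There it leads to a matching problem, a reduction which does not seem to be available for induced subgraphs.

\begin{lemma}\label{lem:limit}
For each $K\ge1$ there is a continuous function $f_K$ on $(0,\infty)$ such that $\psi_K(G(n,p))/n\to f_K(d)$ in probability whenever $np\to d\in(0,\infty)$.
\end{lemma}

The function in Theorem~\ref{thm:main} is
\begin{equation}\label{eq:f}
f(d)=\inf_{K\ge1}f_K(d)=\lim_{K\to\infty}f_K(d).
\end{equation}

Limits of this kind are usually proved by the interpolation method of Bayati, Gamarnik and Tetali~\cite{BGT} (see also~\cite{Gam,Salez}), which compares a random graph with a disjoint union of smaller ones. That method requires a convexity property, and we know of none for $\psi_K$, as a new edge can either destroy a path or join two paths. (For recent progress on Gaussian models without convexity, see~\cite{CIM,Ho}.) In Section~\ref{sec:interpolation} we carry out such a comparison without convexity. We keep one optimal solution fixed and rewire the graph around it, while controlling the relative entropy of the graph. The argument uses the idea of revealing a few random labels from~\cite{Mon,CKPZ}, an estimate in the style of PAC-Bayesian bounds~\cite{Cat}, the continuity of log-likelihoods as in~\cite{PW}, and the link between entropy and concentration from~\cite{Marton}. Lemma~\ref{lem:limit} is deduced in Section~\ref{sec:convergence}.

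The second lemma reduces the number of components without using any fresh randomness.

\begin{lemma}\label{lem:merge}
For every compact interval $\mathcal I\subset(1,\infty)$ there is $\gamma_0>0$ such that for all fixed $d\in\mathcal I$ and $0<\gamma\le\gamma_0$, \whp{} the following holds in $G(n,d/n)$. For every induced linear forest $F$ with $c(F)\le\gamma n$ there is an induced linear forest $F'$ with
$$c(F')\le0.995\gamma n\qquad\text{and}\qquad|F'|\ge|F|-\frac{n}{\log^2(1/\gamma)}.$$
\end{lemma}

The losses are summable when the lemma is iterated, and this makes $f$ continuous (Section~\ref{sec:merge}). We then connect the paths in Section~\ref{sec:connect}, and treat the case $d\to1$ in Section~\ref{sec:young}.

\subsection{Notation}

The order of a graph $G$ is $|G|$, and a \emph{linear forest} is a disjoint union of paths. Logarithms are natural. We write $x\gg y$ if $y>0$ is chosen sufficiently small in terms of $x$ and all earlier constants. Roundings are omitted where they do not matter.

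For a finite set $A$, let $\Delta_A$ be the set of probability vectors on~$A$. For vectors, $|\cdot|$ is the $\ell^1$-norm, $\|\cdot\|$ is the Euclidean norm and $\otimes$ is the tensor product. A uniform average is denoted by $\avg$. We write $\KL$ for relative entropy and $\mathrm I$ for mutual information, and we often use the variational inequality
\begin{equation}\label{eq:DV}
\bE_\nu\, g\le\KL(\nu\|\mu)+\log\bE_\mu\, e^g.
\end{equation}

\section{Interpolation}\label{sec:interpolation}

In this section, we prove that the optimum of any labelling problem on a sparse random edge-coloured graph has a limit. Fix a finite set $A$, a real $a>0$, and functions $h\colon A\to[-1,1]$ and $J_1,\dots,J_q\colon A^2\to[-1,1]$. Let $E$ be a list of pairs from $[N]^2$, each with a colour in~$[q]$. The \emph{score} of $\sigma\in A^N$ is $\sum_vh(\sigma_v)$ plus a term $J_c(\sigma_u,\sigma_v)$ for each pair $(u,v)$ in~$E$, where $c$ is its colour. Let $\opt(E)$ be the maximum score. Let $\Phi(N)=\bE\opt(E)$, where $E$ consists of $\lfloor aN\rfloor$ pairs of each colour, all uniform and independent.

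\begin{theorem}\label{thm:labels}
The sequence $\Phi(N)/N$ converges.
\end{theorem}

The lists for $N$ and $N+1$ can be coupled to differ in $O(1)$ pairs in expectation, so $\Phi(N+1)-\Phi(N)=O(1)$. Hence the upper limit of $\Phi(N)/N$ is approached along the multiples of any given~$n$. It therefore suffices to show that
\begin{equation}\label{eq:goal}
k\Phi(n)\ge\Phi(N)-o(N)
\end{equation}
along every sequence of pairs $(n,N)$ with $n\to\infty$ and $N=kn$. We fix such a sequence.

We will split $[N]$ into $k$ random blocks and replace the pairs of $E$, batch by batch, with new pairs inside the blocks. These are biased so that an optimal labelling for $E$ keeps its score. Adding a batch increases the relative entropy of the current list, and removing one decreases it. We choose the bias so that the two effects almost cancel. For this, the bias must depend on what the current list reveals about the labels, and it must do so continuously.

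\subsection{Predictors}

Let $\sigma,Y$ be random variables with finitely many values, and let $X=X(\sigma,Y)\in\Delta_{A'}^N$ for some finite set~$A'$. Let $\mu$ be the conditional law of $\sigma$ given~$Y$. For a probability measure $\nu$ on the support of $\mu$ and $\lambda>0$, put
$$X(\nu)=\sum_{\sigma'}\nu(\sigma')X(\sigma',Y),\qquad \Pi_\lambda(\nu)=\|X-X(\nu)\|^2+\lambda\KL(\nu\|\mu).$$
Let $\nu_\lambda$ be the minimiser of the strictly convex function $\Pi_\lambda$. We call $M=X(\nu_\lambda)$ the \emph{$\lambda$-predictor} of $X$ given~$Y$. It is a function of both $\sigma$ and~$Y$. The function $\Pi_\lambda(\nu)-\|X(\nu)-M\|^2$ is convex and has the same directional derivatives at $\nu_\lambda$ as~$\Pi_\lambda$. Thus
\begin{equation}\label{eq:convex}
\Pi_\lambda(\nu)\ge\Pi_\lambda(\nu_\lambda)+\|X(\nu)-M\|^2\qquad\text{for all }\nu.
\end{equation}
Set $\err(\lambda)=\bE\,\Pi_\lambda(\nu_\lambda)/N$. This is non-decreasing in $\lambda$, and taking $\nu=\mu$ shows that it lies in $[0,2]$.

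A \emph{sample} of $X$ consists of a uniformly random position $v\in[N]$ and a symbol drawn from~$X_v$. The next result says that, if $\err$ is nearly constant over a long range, then a few samples reveal $M$, and a little further information reveals nothing more about~$X$.

\begin{prop}\label{prop:predict}
Let $U$ be a random variable which includes $s$ samples of $X$, drawn independently given $(\sigma,Y)$. For all $\lambda,\lambda'>0$, the $\lambda$-predictor $M$ satisfies
$$\bE\big\|M-\bE[X\mid Y,U]\big\|^2\le N(\err(\lambda')-\err(\lambda))+\frac{N^2}{2s\lambda'}+\lambda\,\mathrm I(\sigma;U\mid Y).$$
\end{prop}

\begin{proof}
Let $\hat X$ be $N/s$ times the sum of the indicator vectors of the samples. Then $\xi=\hat X-X$ has mean zero given $(\sigma,Y)$. Let $\hat\nu$ minimise
$$\Pi_{\lambda'}(\nu)-2\inn{X(\nu)}{\xi}=\|X\|^2+\|X(\nu)\|^2-2\inn{X(\nu)}{\hat X}+\lambda'\KL(\nu\|\mu).$$
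The right-hand side shows that $X(\hat\nu)$ is determined by $(Y,U)$. Comparing $\hat\nu$ with $\nu_{\lambda'}$ and applying~\eqref{eq:DV}, we get
$$\|X-X(\hat\nu)\|^2\le\Pi_{\lambda'}(\nu_{\lambda'})-2\inn{X(\nu_{\lambda'})}{\xi}+\lambda'\log\sum_{\sigma'}\mu(\sigma')e^{2\inn{X(\sigma',Y)}{\xi}/\lambda'}.$$
Given $(\sigma,Y)$, the middle term has mean zero, and by Hoeffding's lemma each exponential has mean at most $\exp(N^2/(2s\lambda'^2))$. By Jensen's inequality,
$$\bE\big\|X-\bE[X\mid Y,U]\big\|^2\le\bE\|X-X(\hat\nu)\|^2\le N\err(\lambda')+\frac{N^2}{2s\lambda'}.$$
Now take expectations in~\eqref{eq:convex}, with $\nu$ the conditional law of $\sigma$ given $(Y,U)$. For this choice, $X(\nu)=\bE[X\mid Y,U]$ and $\bE\KL(\nu\|\mu)=\mathrm I(\sigma;U\mid Y)$.
\end{proof}

\subsection{The rewiring process}

Fix a small $\eps>0$ and choose constants
$$\eps\gg\frac1B\gg\frac1R,\frac1L\gg\zeta\gg\eta\gg\frac1{\ell_1}\gg\frac1{T_1}\gg\dots\gg\frac1{\ell_L}\gg\frac1{T_L},$$
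where $R,L,T_j$ are integers and $q\mid T_1\mid\dots\mid T_L$. Put $T_0=1$ and $T=T_L$.

The following objects are fixed after $\zeta$ and before~$\eta$. Let $A_0=A$. For $j\in[L]$, take a finite $\zeta/2$-net $Q_j\subset\Delta_{A_{j-1}}$ and set $A_j=A_{j-1}\times Q_j$. Define $r_j\colon\Delta_{A_{j-1}}\to\Delta_{Q_j}$ by letting $r_j(y)(z)$ be proportional to $(\zeta-|y-z|)_+$. This map is Lipschitz, and $r_j(y)$ is supported within distance $\zeta$ of~$y$. We may assume that $\log|A_L|\le1/\eta$.

After discarding $O(1)$ pairs, split $E$ into monochromatic batches $E_1,\dots,E_T$ of $m_0$ pairs each, and let $m=Tm_0\sim qaN$. Call a list of pairs \emph{sparse} if its squared degrees sum to at most $C_0N$, for a constant $C_0$ that is large in terms of~$R$. By Chebyshev's inequality $E$ is sparse \whp, and we condition on this event. Let $\sigma$ be an optimal labelling for $E$ and write $x=(\sigma,E)$. The expected score of $\sigma$ is $\Phi(N)-o(N)$.

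Independently of $x$, take a uniformly random partition $\cV=(V_1,\dots,V_k)$ of $[N]$ into blocks of size~$n$. A pair $(u,v)$ is \emph{inner} if $u$ and $v$ lie in the same block. In round $t\in[T]$ we will produce a list $C_t$ of $Rm_0$ \emph{trials}, each consisting of an inner pair and a bit. Let $C=(C_1,\dots,C_T)$.

For $0\le j\le L$, divide $[T]$ into $T_j$ equal intervals, said to have \emph{level}~$j$. For such an interval $I$, let $Y_I=(\cV,C_{<I},E_{>I})$, where $C_{<I}$ lists the trials of the rounds before $I$, and $E_{>I}$ lists the batches after~$I$. In particular $Y_t=(\cV,C_{<t},E_{>t})$, and $Y_t$ determines $Y_I$ if $t\in I$.

Each interval $I$ of level $j$ has a vector of \emph{types} $X^j\in\Delta_{A_j}^N$. It is a function of $(\sigma,Y_I)$ and is defined when $I$ begins, in increasing order of level. For $j=0$, let $X^0_v$ be the point mass at~$\sigma_v$. For $j\ge1$, let $X^{j-1}$ belong to the \emph{parent} of $I$, that is, the interval of level $j-1$ containing~$I$. Consider predictors of $X^{j-1}$ given~$Y_I$. By the pigeonhole principle, there is a deterministic $\lambda_I\in\{\ell_j\eta^{-3i}:0\le i\le2/\eta\}$ with
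\begin{equation}\label{eq:flat}
\err(\lambda_I/\eta^3)-\err(\lambda_I)\le\eta.
\end{equation}
Let $M^j$ be the $\lambda_I$-predictor, and set $X^j_v=X^{j-1}_v\otimes r_j(M^j_v)$.

Now consider round~$t$. We suppress $t$ in the notation, and write $X=X^L$ for the types of the interval $\{t\}$. Define
$$\alpha=\avg_{v\in[N]}X_v,\qquad\beta=\alpha\otimes\alpha,\qquad\rho=\avg_{(u,v)\in E_t}X_u\otimes X_v.$$
With all operations taken entrywise on $A_L^2$, let
$$W=\eps+(1-\eps)\min\Big\{B,\frac{\rho}{\beta+\eta}\Big\},\qquad\tau=(\rho-B(\beta+\eta))_+.$$
Since $\eta B|A_L|^2\le\zeta$, we have
\begin{equation}\label{eq:W}
\big|\beta W-\eps\beta-(1-\eps)(\rho-\tau)\big|\le\zeta.
\end{equation}
Put $w(u,v)=\inn{X_u\otimes X_v}{W}\in[\eps,B]$. Each trial of round $t$ independently picks a uniform inner pair $(u,v)$ and sets its bit to $1$ with probability $w(u,v)/R$. In that case the pair is \emph{accepted}, and it gets the colour of~$E_t$.

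\subsection{Concentration}

We first show that the blocks have nearly equal type statistics.

\begin{lemma}\label{lem:balance}
In every round, $\bE\big|\avg_{(u,v)\text{ inner}}X_u\otimes X_v-\beta\big|=o(1)$.
\end{lemma}

\begin{proof}
Consider the values of $x$ that agree with $E_{>I}$. By Bayes' formula, the probability of such a value given $Y_I$ is proportional to its prior probability times one factor, $w(u,v)/R$ or $1-w(u,v)/R$, for each trial in $C_{<I}$. The factors are computed from that value of~$x$. By induction, all types are functions of $(x,C)$ that do not involve~$\cV$.

We claim that if $C$ and $C'$ have sparse lists of pairs and differ in $o(N)$ trials before $I$, then the two type vectors of $I$ have squared distance $o(N)$, uniformly in~$x$. Use induction in the order in which the types were defined. By sparsity and the Cauchy--Schwarz inequality, $\alpha$ and $\rho$, and therefore $W$, differ by $o(1)$ in each round before~$I$. The logarithm of each factor above is a bounded Lipschitz function of $(X_u,X_v,W)$. Using sparsity again, the logarithms of the two products differ by $o(N)$, uniformly in~$x$. Hence the two conditional laws $\mu,\mu'$ of $\sigma$ have the same support, on which $|\log(\mu/\mu')|=o(N)$. Together with the induction hypothesis for the parent of $I$, this shows that the two functions $\Pi_{\lambda_I}$ differ uniformly by $o(N)$. So the minimiser of one is within $o(N)$ of minimising the other. By~\eqref{eq:convex} the predictors have squared distance $o(N)$, and the claim follows since $r_j$ is Lipschitz.

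Now fix~$x$. We generate the process from $O(N)$ independent \emph{seeds}. Let $\pi$ be a uniform permutation, written as the product of the transpositions $(i\ s_i)$ with independent uniform $s_i\in[i]$. Let $\cV$ be the image under $\pi$ of a fixed partition. For each trial take a uniform inner pair of the fixed partition and apply $\pi$ to it. Take also a uniform mark in $[0,1]$, and accept the pair if the mark is below the threshold $w(u,v)/R$.

Call a seed vector \emph{good} if the list of all trial pairs is sparse and, for every $\delta\ge N^{-1/3}$, at most $5\delta Rm$ marks lie within $\delta$ of their thresholds. The number of such marks is dominated by a binomial variable with mean at most $2\delta Rm$. By Chebyshev's inequality, and Chernoff's bound for dyadic~$\delta$, the seed vector is good \whp.

Suppose that two good seed vectors differ in $o(N)$ coordinates. Then the permutations differ in $o(N)$ places, and by sparsity so do the trial pairs. If the trials before round $t$ differ in $o(N)$ places, then by the claim all but $o(N)$ thresholds of round $t$ differ by $o(1)$. So only $o(N)$ bits of round $t$ differ, and by induction this holds in all rounds. In a given round, let $\alpha_i=\avg_{v\in V_i}X_v$. We conclude that the two seed vectors satisfy $\avg_i|\alpha_i-\alpha_i'|=o(1)$.

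Rounded to precision $1/n$, the vector $(\alpha_i)_{i\in[k]}$ takes at most $(n+1)^{k|A_L|}=e^{o(N)}$ values. Some value $(\alpha_i^*)$ is therefore taken on a set of good seed vectors of probability $e^{-o(N)}$. By the bounded differences inequality, \whp{} the seed vector is within Hamming distance $o(N)$ of this set. Hence $\avg_i\bE[|\alpha_i-\alpha_i^*|\mid x]=o(1)$, uniformly in~$x$. By symmetry, all $\alpha_i$ have the same law given~$x$. So they are all within $o(1)$ in mean of a single vector, and thus of their average~$\alpha$. The lemma follows, because the average in its statement equals $\avg_i\alpha_i\otimes\alpha_i$.
\end{proof}

\subsection{Relative entropy}

From now on all laws and mutual informations are conditional on~$\cV$. Under the \emph{reference law}, the pairs of $E$ are uniform, the trial pairs are uniform inner pairs, the bits have mean $1/R$, and all these are independent. For a part $S$ of $(E,C)$ and a random variable $O$, let $D(S\mid O)$ be the expected relative entropy of the law of $S$ given $O$ with respect to the reference law. Then $D(E)=o(1)$, and for disjoint parts $S,S'$ we have
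\begin{equation}\label{eq:chain}
\begin{aligned}
D(S,S'\mid O)&=D(S\mid O)+D(S'\mid S,O),\\
D(S\mid O,O')&=D(S\mid O)+\mathrm I(S;O'\mid O).
\end{aligned}
\end{equation}
In particular, conditioning increases~$D$. Our aim is to show that $D(C)$ is small.

Let $\phi(y)=y\log y-y+1$. For $y\le B$, the inequality $\log z\le z-1$ gives
$$R\cdot\KL\big(\mathrm{Ber}(y/R)\,\|\,\mathrm{Ber}(1/R)\big)\le\phi(y)+\frac{(y-1)^2}{R-1}\le\phi(y)+\eps.$$
Suppose that $O$ is a function of $(x,\cV,C_{<t})$ and of randomness independent of the process. Let $\cF_i$ consist of $\cV$, $O$ and the first $i-1$ trials of round~$t$. By the chain rule,
\begin{equation}\label{eq:cost}
\frac{D(C_t\mid O)}{m_0}\le\eps+\avg_i\bE\avg_{(u,v)\text{ inner}}\phi\big(\bE[w(u,v)\mid\cF_i]\big).
\end{equation}
In the other direction, if $O$ determines a function $g$ on $[N]^2$, then~\eqref{eq:DV} gives
\begin{equation}\label{eq:gain}
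\frac{D(E_t\mid O)}{m_0}\ge\bE\Big[\avg_{E_t}g-\avg_{[N]^2}e^g+1\Big].
\end{equation}
By \emph{revealing} $W$ or $\alpha$ we mean adding it to the conditioning after rounding to precision $1/N$. This adds only $O(\log N)$ information. The rounding causes errors $o(1)$, which we absorb without further comment.

For random scalars or vectors depending on $t$, write $U\simeq U'$ if $\avg_t\bE|U-U'|=O(\zeta)$, and $U\lesssim U'$ if $(U-U')_+\simeq0$. The implicit constant may depend only on $\eps$, $B$ and the data of Theorem~\ref{thm:labels}. If $U,U'$ also depend on a vertex, an inner pair or a trial number, we average over these as well.

For a random $\overline W\colon A_L^2\to[\eps,B]$, put $\Psi(\overline W)=\inn{\rho}{\log\overline W}-\inn{\beta}{\overline W}+1$. From~\eqref{eq:W} and $\log\overline W\le\overline W-1$ we obtain the implication
\begin{equation}\label{eq:algebra}
\inn{\beta}{(W-\overline W)\log\overline W}\simeq0
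\ \Longrightarrow\
\inn{\beta}{\phi(\overline W)}\lesssim(1-\eps)\big(\Psi(\overline W)-\inn{\tau}{\log\overline W}\big).
\end{equation}

\begin{lemma}\label{lem:top}
Let $\Gamma=\frac1m\sum_tD(E_t\mid\sigma,Y_t)$ and $c_1=1+\frac{\log|A|}{qa}$. Then $\Gamma\le c_1/\eps$ and $\avg_t\bE|\tau|\le\eps/\log(1/\eps)$.
\end{lemma}

\begin{proof}
By~\eqref{eq:chain},
$$m\Gamma\le D(E\mid\sigma,C)=D(E)+\mathrm I(E;\sigma)+\mathrm I(E;C\mid\sigma)\le o(1)+N\log|A|+D(C\mid x).$$
Apply~\eqref{eq:cost} with $O=(x,C_{<t})$. By convexity of $\phi$ and Lemma~\ref{lem:balance},
$$D(C\mid x)/m\le\eps+\avg_t\bE\inn{\beta}{\phi(W)}+o(1).$$
Next, reveal $W$ and apply~\eqref{eq:gain} with $g(u,v)=\inn{X_u\otimes X_v}{\log W}$. As $\avg e^g\le\inn\beta W$ by convexity, we get $\avg_t\bE\Psi(W)\le\Gamma+o(1)$. Finally, $W\ge B/2$ wherever $\tau>0$. So~\eqref{eq:algebra} with $\overline W=W$ yields
$$\Gamma\le c_1+(1-\eps)\Big(\Gamma-\log(B/2)\avg_t\bE|\tau|\Big).$$
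Both assertions follow, since $\Gamma$ is finite and non-negative and $B$ is large.
\end{proof}

We now introduce $L+1$ observers, who see samples of the types. The samples have no influence on the process. For each $j\in[L]$, whenever an interval of level $j-1$ begins, draw $\lceil\eta^2N/\ell_j\rceil$ fresh samples of its vector $X^{j-1}$. Call them \emph{$j$-samples}. The position of a sample is independent of the process and of the other samples. So each sample adds at most $\log|A_L|\le1/\eta$ to any mutual information considered below, and all $j$-samples together add at most $T_{j-1}N/\ell_j$.

For $j\in[L+1]$, let $O_j(t)$ consist of all $i$-samples with $i\ge j$ drawn for intervals that begin no later than round~$t$. Define
$$\cost_j=\frac1m\sum_tD(C_t\mid Y_t,O_j(t)),\qquad\gain_j=\frac1m\sum_tD(E_t\mid Y_t,O_j(t)).$$
The main estimate bounds the cost for each observer by the gain for the next better informed one.

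\begin{lemma}\label{lem:compare}
For every $j\in[L]$ we have $\cost_{j+1}\le\gain_j+3\eps$.
\end{lemma}

\begin{proof}
In round $t$, let $I_i$ be the interval of level $i$ containing $t$, and let $I=I_j$. Write
$$X_v=P_v\otimes Z_v,\qquad\text{where }P=X^{j-1}\text{ and }Z_v=r_j(M^j_v)\otimes\dots\otimes r_L(M_v^L).$$
Accordingly, elements of $A_L$ are pairs $(y,z)$ with $y\in A_{j-1}$ and $z\in Q_j\times\dots\times Q_L$. The first coordinate of $z$ is a probability vector on $A_{j-1}$, which we denote by~$\bar z$. Put
$$\overline W(z,z')=\sum_{y,y'}\bar z(y)\bar z'(y')\,W((y,z),(y',z')),$$
and regard this also as a function on~$A_L^2$.

\smallskip\noindent\emph{Step 1: recovering $Z$.}
Let $S_i$ consist of the first $\lceil\eta^2N/\lambda_{I_i}\rceil$ samples drawn for the parent of~$I_i$, and let $\hat M^i=\bE[X^{i-1}\mid Y_{I_i},S_i]$. Proposition~\ref{prop:predict} with $\lambda'=\lambda_{I_i}/\eta^3$ and~\eqref{eq:flat} give
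\begin{equation}\label{eq:decode}
\bE\|M^i-\hat M^i\|^2\le\eta N+\eta N/2+\eta N+O(1)\le3\eta N.
\end{equation}
Define $\hat Z$ like $Z$, using $\hat M^j,\dots,\hat M^L$, and let $\delta_v=|Z_v-\hat Z_v|\le2$. Since $\zeta\gg\eta$, we have $\bE\avg_v\delta_v\le e^{-4/\zeta}$.

We need these errors to be small on $E_t$ as well. Given $(\sigma,Y_t)$, the samples $S_j,\dots,S_L$ determine $(\delta_v)$ and are independent of~$E_t$. Apply~\eqref{eq:gain} with $O=(\sigma,Y_t,S_j,\dots,S_L)$ and $g(u,v)=(\delta_u+\delta_v)/\zeta$. Here $\avg e^g-1\le e^{4/\zeta}\avg_v\delta_v$, so Lemma~\ref{lem:top} gives
\begin{equation}\label{eq:ends}
\avg_t\bE\avg_{(u,v)\in E_t}(\delta_u+\delta_v)\le\zeta(\Gamma+1)=O(\zeta).
\end{equation}
Now $\hat Z$ is determined by $(Y_t,O_j(t))$. Reveal $W$ and apply~\eqref{eq:gain} with $g(u,v)=\inn{\hat Z_u\otimes\hat Z_v}{\log\overline W}$. By convexity and~\eqref{eq:ends},
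\begin{equation}\label{eq:gainj}
\avg_t\bE\Psi(\overline W)\le\gain_j+O(\zeta).
\end{equation}

\smallskip\noindent\emph{Step 2: the conditional law of $P$.}
Consider one trial of round~$t$. Let $\cF$ consist of $Y_t$, the earlier trials of this round, $O_{j+1}(t)$, $S_j$, and the revealed $W$ and~$\alpha$. It determines~$\hat Z$. We bound the information about $\sigma$ that $\cF$ adds to $Y_I$, taking its parts in the following order.
\begin{itemize}
\item The batches $E_{t'}$ with $t<t'\in I$ add at most $D((E_{t'})_{t'\in I}\mid\sigma,Y_I)$. By~\eqref{eq:chain}, the average of this over $t$ is at most $m\Gamma/T_j$.
\item The trials from $I$, in chronological order, add at most $\log2$ each, because each pair is independent of the past. Their total is at most $Rm/T_j$.
\item The samples in $O_{j+1}(t)$ add at most $\sum_{i>j}T_{i-1}N/\ell_i$.
\item The samples in $S_j$ add the amount already allowed for in~\eqref{eq:decode}, and $W,\alpha$ add $o(N)$.
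\end{itemize}
Recall that $\lambda_I$ is bounded in terms of $\ell_j$ and~$\eta$. By the choice of constants, Proposition~\ref{prop:predict} gives $\avg_t\bE\|M^j-\bE[P\mid\cF]\|^2\le4\eta N$. Hence $\bE[P_v\mid\cF]\simeq M^j_v$.

Form $\cF'$ by adding to $\cF$, for each block, a uniform vertex $u$ of that block and a symbol drawn from~$P_u$. This adds at most $k\log|A_L|=o(N)$ information, so also $\bE[P_v\mid\cF']\simeq M^j_v$. Let $v\in V_i$. Given $\cF$ and the vertex $u$ chosen in $V_i$, the vector $\bE[P_u\otimes P_v\mid\cF]$ is the mean of $\mathbf 1_y\otimes\bE[P_v\mid\cF']$, where $y$ is the symbol drawn at~$u$. Therefore
$$\avg_{u\in V_i}\big|\bE[P_u\otimes P_v\mid\cF]-\bE[P_u\mid\cF]\otimes\bE[P_v\mid\cF]\big|\le\bE\Big[\big|\bE[P_v\mid\cF']-\bE[P_v\mid\cF]\big|\Bigm|\cF\Big].$$
It follows that $\bE[P_u\otimes P_v\mid\cF]\simeq M^j_u\otimes M^j_v$ for inner pairs.

\smallskip\noindent\emph{Step 3: comparison.}
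Since $Z_v\simeq\hat Z_v$, and $\cF$ determines $\hat Z$ and the revealed $W$, Step~2 gives
$$\bE[w(u,v)\mid\cF]\simeq\inn{M^j_u\otimes Z_u\otimes M^j_v\otimes Z_v}{W}\simeq\inn{X_u\otimes X_v}{\overline W}.$$
The second relation holds because $|\bar z-M^j_v|\le\zeta$ whenever $Z_v(z)>0$. The function $\phi$ is convex and Lipschitz on $[\eps,B]$, and conditioning increases~$D$. So~\eqref{eq:cost} and Lemma~\ref{lem:balance} imply
\begin{equation}\label{eq:costj}
\cost_{j+1}\le\eps+\avg_t\bE\inn{\beta}{\phi(\overline W)}+O(\zeta).
\end{equation}
As $\alpha$ has been revealed, we similarly have
$$\alpha\simeq\bE[\alpha\mid\cF]\simeq\avg_vM^j_v\otimes Z_v\simeq\tilde\alpha,\qquad\text{where }\tilde\alpha(y,z)=\bar z(y)\avg_vZ_v(z).$$
By the definition of $\overline W$, we have $\inn{\tilde\alpha\otimes\tilde\alpha}{(W-\overline W)\log\overline W}=0$. Thus~\eqref{eq:algebra} applies. Combining it with \eqref{eq:gainj}, \eqref{eq:costj} and Lemma~\ref{lem:top}, we obtain
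\[\cost_{j+1}\le\eps+\gain_j+\log(1/\eps)\avg_t\bE|\tau|+O(\zeta)\le\gain_j+3\eps.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:labels}]
Let $H_t=(C_{\le t},E_{>t})$, so that $H_0=E$ and $H_T=C$. For $j\in[L+1]$, the chain rule gives
$$D(H_t\mid O_j(t))-D(H_{t-1}\mid O_j(t))=D(C_t\mid Y_t,O_j(t))-D(E_t\mid Y_t,O_j(t)).$$
Sum over~$t$, with $O_j(0)$ empty. Passing from $O_j(t-1)$ to $O_j(t)$ increases $D$ by a total of at most $\sum_iT_{i-1}N/\ell_i\le\eps m$. Hence
$$D(C)/m\le\cost_j-\gain_j+\eps+o(1).$$
We average over $j\in[L+1]$ and use Lemma~\ref{lem:compare}. Since $\gain_{L+1}\ge0$, and $\cost_1\le B^2$ by~\eqref{eq:cost}, this gives
\begin{equation}\label{eq:small}
D(C)/m\le B^2/L+4\eps+o(1)\le6\eps.
\end{equation}

Let $E'$ be the list of accepted pairs. In round $t$, view the function $J_c$ for the colour of $E_t$ as a function $J$ on~$A_L^2$. Each $X_v$ is supported on elements with first coordinate~$\sigma_v$, so $E_t$ contributes $m_0\inn\rho J$ to the score of~$\sigma$. By Lemma~\ref{lem:balance}, the pairs accepted in this round contribute $m_0\bE\inn{\beta W}{J}+o(N)$ in expectation. By~\eqref{eq:W} and Lemma~\ref{lem:top},
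$$\bE\opt(E')\ge\Phi(N)-4\eps m-o(N).$$

Write $\bE_0$ for expectation under the reference law. Under that law, each block receives $an+O(\sqrt n)$ uniform pairs of each colour, with the error measured in mean. So $\bE_0\opt(E')=k\Phi(n)+o(N)$. Expose the $Rm$ trials one by one. Each martingale increment of $\opt(E')$ is the centred version of a variable $g$ with $|g|\le1$ that vanishes unless the pair is accepted. For $0<\theta\le1$, its conditional moment generating function at $\theta$ is at most $\exp(\bE_0[e^{\theta g}-1-\theta g])\le e^{\theta^2/R}$. Thus~\eqref{eq:DV} gives
$$\theta\big(\bE\opt(E')-\bE_0\opt(E')\big)\le D(C)+\theta^2m.$$
With $\theta=\sqrt\eps$ and~\eqref{eq:small}, we conclude that $k\Phi(n)\ge\Phi(N)-11\sqrt\eps\,m-o(N)$. As $\eps$ was arbitrary, \eqref{eq:goal} follows.
\end{proof}

\section{Convergence}\label{sec:convergence}

In this section, we express $\psi_K$ as a labelling problem. The edge colours allow us to enforce the degree condition.

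\begin{proof}[Proof of Lemma~\ref{lem:limit}]
Deleting one vertex from a linear forest lowers $|F|-Kc(F)$ by at most $K+1$. So changing the edges at one vertex changes $\psi_K$ by at most $K+1$. By vertex exposure, $\psi_K$ is \whp{} within $o(n)$ of its mean. Also, $\bE\psi_K(G(n,d/n))/n$ is $(K+1)$-Lipschitz in~$d$. It remains to prove that this mean converges for fixed~$d$.

Fix $q$, and let $A$ consist of a symbol $*$ and all subsets of $[q]$ of size at most~$2$. Put $h(*)=0$, and $h(y)=1-K$ for $y\ne*$. Let
$$J_c(y,y')=\begin{cases}0&\text{if $y=*$ or $y'=*$},\\ K&\text{if $y,y'\neq*$ and }c\in y\cap y',\\-2K&\text{otherwise.}\end{cases}$$
Suppose first that $E$ is a simple graph with a proper edge colouring. If $S$ induces a linear forest $F$, label each vertex of $S$ with the colours of its edges in $F$, and all other vertices with~$*$. The score is $|F|-Kc(F)$.

Conversely, consider an optimal labelling. Every vertex meets at most two edges of value~$K$. If an edge has value $-2K$, we can therefore relabel one of its ends with $*$ without lowering the score. When no such edge remains, the set $S$ of vertices not labelled $*$ induces a union of paths and cycles. The score is then $|S|$ minus $K$ times the number of paths. After deleting a vertex from each cycle, we see that $0\le\opt(E)-\psi_K(E)\le(K+1)z$, where $z$ is the maximum number of disjoint cycles in~$E$.

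Now let $E$ be the random list on $[n]$ with $a=d/(2q)$. It can be coupled with $G(n,d/n)$ so that they differ in $o(n)$ edges in expectation. It becomes simple and properly coloured after the deletion of $O(n/q)+O(1)$ pairs in expectation. Moreover $\bE z=o(n)$, since the expected number of cycles of any fixed length is bounded. Hence
$$\big|\bE\psi_K(G(n,d/n))-\Phi(n)\big|\le O(n/q)+o(n),$$
with an implicit constant depending only on $d$ and~$K$. After rescaling $h$ and the $J_c$, Theorem~\ref{thm:labels} shows that $\Phi(n)/n$ converges for each~$q$. Letting $q\to\infty$ completes the proof.
\end{proof}

\section{Merging}\label{sec:merge}

In this section, we prove Lemma~\ref{lem:merge} and deduce that $f$ is continuous. Balls around vertices on long paths tend to grow quickly, so many components of the forest are joined by short paths. Such a path will usually touch other components. We delete a small random proportion of the components, and find that enough of the short paths become usable.

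Call a vertex $v$ \emph{$R$-typical} if
\begin{itemize}
\item every vertex within distance $5R$ of $v$ has degree at most $R$, and
\item either no vertex has distance exactly $R$ from $v$, or at least $R^{10}$ vertices do.
\end{itemize}

\begin{prop}\label{prop:typical}
Let $\mathcal I\subset(1,\infty)$ be compact and let $R$ be large in terms of $\mathcal I$. For each $d\in\mathcal I$, \whp{} all but at most $n/R^{10}$ vertices of $G(n,d/n)$ are $R$-typical.
\end{prop}

\begin{proof}
By local convergence, the proportion of atypical vertices tends in probability to the probability that the root of a Poisson$(d)$ Galton--Watson tree is atypical. The first condition fails with probability at most $(5R+1)d^{5R}(ed/R)^R\le e^{-R}$.

Let $Z_R$ be the size of generation $R$, let $g_R$ be the $R$th iterate of $g(s)=e^{d(s-1)}$, and put $s_0=1-R^{-10}$. Then
$$\bP[0<Z_R<R^{10}]\le4\,\bE\big[s_0^{Z_R}\mathbf 1_{Z_R>0}\big]=4(g_R(s_0)-g_R(0)).$$
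The map $g$ has the repelling fixed point $1$, and a fixed point $s_*<1$ with $g'(s_*)<1$ which attracts $[0,1)$. After $O(\log R)$ steps, the orbits of $s_0$ and $0$ therefore lie in a neighbourhood of $s_*$ on which $g$ is a contraction. So the right-hand side is $e^{-\Omega(R)}$. By compactness, the constants can be chosen uniformly for $d\in\mathcal I$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:merge}]
Set
$$\ell=1/\gamma,\qquad R=\lceil(\log\ell)^{1/3}\rceil,\qquad\delta=R^{-7},\qquad D=\delta^{-3R^2}.$$
If $\gamma_0$ is small, then $DR^{5R}\le\sqrt\ell$. Assume that $G$ satisfies the conclusion of Proposition~\ref{prop:typical}, and that all but $o(n)$ balls of radius $\ell^3$ in $G$ induce trees. Both hold \whp.

Let $F$ be given. Delete every $\ell^2$th vertex of each path. This costs at most $\gamma^2n$ vertices and creates at most $\gamma^2n$ new components. Then discard the components with fewer than $2\delta\ell$ vertices, and those containing a vertex whose ball of radius $\ell^3$ is not a tree. This costs at most $4\delta n+o(n)$ vertices. Call the remaining paths \emph{segments}, and let $\cP$ be the set of segments. If $|\cP|\le\gamma n/2$, we are done. So assume that $\gamma n/2\le|\cP|\le(1+\gamma)\gamma n$.

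Choose one end of each segment as its \emph{head}. Mark the vertices of the segment at distances $3R,6R,\dots$ from the head, up to distance~$\delta\ell$. Each segment has at least $\ell/(4R^8)$ marked vertices. Distances along a segment equal distances in~$G$. In particular, the ball of radius $R$ around a typical marked vertex has at least $R^{10}$ vertices.

A \emph{link} is a path of length at most $2R$ between typical marked vertices of two different segments, called its \emph{end segments}. Let $\cL$ be a maximal family of links such that any two have distance at least $2$ in $G$, and each segment is an end segment of at most $D$ of them. We claim that
\begin{equation}\label{eq:links}
|\cL|\ge D|\cP|/4.
\end{equation}
If not, then at least half of the segments are end segments of fewer than $D$ links. They carry at least $n/(16R^8)$ marked vertices. At most $n/R^{10}$ of these are atypical. A vertex within distance $2R+1$ of a link is within distance $4R+1$ of a typical end of that link, so there are at most $|\cL|R^{5R}\le n/\sqrt\ell$ such vertices for the links in~$\cL$. More than $n/R^{10}$ marked vertices remain, and hence two of them have intersecting balls of radius~$R$. Their distance is at most $2R$, so they lie on different segments. A shortest path between them can be added to $\cL$, which contradicts maximality. This proves~\eqref{eq:links}.

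A segment \emph{blocks} $e\in\cL$ if it is not an end segment of $e$, but has a vertex on $e$ or adjacent to~$e$. Each link has at most $(2R+1)(R+1)\le3R^2$ blockers.

Two links $e,e'\in\cL$ with a common end segment $P$ have no common blocker. Indeed, suppose that $Q$ blocks both. Then $P,Q,e,e'$ lie in a ball which induces a tree. Since $F$ is induced, the path from $P$ to $Q$ in this tree has an internal vertex~$z$. Both $e\cup Q$ and $e'\cup Q$ induce connected graphs that meet~$P$. So $z$ lies on both $e$ and $e'$, which is impossible.

Now delete each segment independently with probability~$\delta$. All blockers of a given link are deleted with probability at least $1/D$. Call the link \emph{active} if this happens and an independent coin shows heads, where the coin is biased so that the link is active with probability exactly $1/(10D)$. For two links with a common end segment, these events are independent. Call a link \emph{chosen} if it is active, neither of its end segments is deleted, and no other link at these segments is active. This has probability at least
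$$\frac1{10D}\Big(1-2\delta-\frac{2D}{10D}\Big)\ge\frac1{20D}.$$
By~\eqref{eq:links}, the expected number of chosen links is at least $|\cP|/80$. There are never more than $|\cP|/2$, so with probability at least $1/80$ there are at least $|\cP|/160$. By Markov's inequality, the deleted segments have more than $100\delta n$ vertices with probability at most $1/100$. Fix an outcome with at least $|\cP|/160$ chosen links and at most $100\delta n$ deleted vertices.

For each chosen link $e$ with end segments $P,P'$, the graph $G[P\cup e\cup P']$ is a tree. Replace $P$ and $P'$ by the path in this tree between their ends that are not heads. This path leaves $P$ at a vertex of $e$, so it misses at most $\delta\ell+2R\le2\delta\ell$ vertices of $P$, and likewise for~$P'$. The links have distance at least $2$ from each other, and all blockers of chosen links are gone. So the new paths and the other surviving segments form an induced linear forest~$F'$. It satisfies $c(F')\le\frac{159}{160}|\cP|\le0.995\gamma n$ and
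\[|F|-|F'|\le\gamma^2n+4\delta n+o(n)+100\delta n+2\delta\ell|\cP|\le110\delta n\le n/\log^2\ell.\qedhere\]
\end{proof}

\begin{cor}\label{cor:continuous}
On every compact interval in $(1,\infty)$ we have $0\le f_K-f=O(1/\log K)$ uniformly. The function $f$ is continuous and positive on $(1,\infty)$.
\end{cor}

\begin{proof}
Let $K$ be large. Start with an optimal forest for $\psi_K$, and apply Lemma~\ref{lem:merge} with $\gamma=0.995^i/K$ for $i=0,\dots,r-1$. For all $K'$ and $r$ this gives
$$f_{K'}(d)\ge f_K(d)-\sum_{i\ge0}\frac1{(\log K+i/200)^2}-K'\cdot0.995^r.$$
Let $r\to\infty$ and then $K'\to\infty$ to obtain the first assertion. So $f$ is a locally uniform limit of continuous functions. Since $\ip(G)\le\psi_K(G)+K$, the theorem of \L{}uczak~\cite{L93} and Suen~\cite{Suen} shows that $f(d)>0$ for all $d>1$.
\end{proof}

\section{Connecting}\label{sec:connect}

In this section, we treat the case in which $np$ tends to a constant $d>1$. By Corollary~\ref{cor:continuous}, we can afford to reserve a small linear number of vertices. We then follow the connecting argument of~\cite{Glock,DGK}, which uses the following consequence of depth-first search.

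\begin{lemma}[{\cite{BKS}, see \cite[Section~4]{DGK}}]\label{lem:DFS}
Suppose that a digraph on $M\ge5k$ vertices has an edge from $S$ to $T$ for all disjoint vertex sets $S,T$ of size~$k$. Then it has a directed cycle of length at least $M-4k$.
\end{lemma}

\begin{prop}\label{prop:constant}
If $np\to d\in(1,\infty)$, then $\ip(G)/n$ and $\hole(G)/n$ tend to $f(d)$ in probability.
\end{prop}

\begin{proof}
The upper bounds follow from Lemma~\ref{lem:limit}, as $\hole(G)-1\le\ip(G)\le\psi_K(G)+K$ for every~$K$.

For the lower bound, let $\eps>0$ be small in terms of~$d$. By continuity, there is $0<\delta<1/(4d)$ with $(1-\delta)f((1-\delta)d)>f(d)-\eps$. Partition the vertex set into $V_1,V_2$ with $|V_2|=\delta n$. By Chernoff's bound, \whp{} $G[V_2]$ has at most $\delta n/4$ edges, and hence a set $I$ of $\delta n/2$ isolated vertices.

Let $L$ be large in terms of $d,\eps,\delta$, and let $K=L^2$. By Lemma~\ref{lem:limit}, \whp{} $G[V_1]$ has an induced linear forest with at least $(f(d)-\eps)n$ vertices and at most $n/K$ components. By deleting at most $2n/L$ vertices, we obtain an induced linear forest $F$ consisting of $M$ paths of order exactly $L$, where $ML\ge(f(d)-2\eps)n$. Orient these paths.

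Now expose the edges between $I$ and~$F$. Say that $y\in I$ \emph{joins} a path $P$ to another path $P'$ if $y$ has exactly two neighbours in $F$, one among the last $\eps L$ vertices of $P$ and one among the first $\eps L$ vertices of~$P'$. Fix disjoint sets $S,T$ of $\eps M$ paths each. Independently for each $y\in I$, the probability that $y$ joins a path of $S$ to a path of $T$ is
$$(\eps^2MLp)^2(1-p)^{ML-2}\ge b,$$
where $b>0$ depends only on $d$ and~$\eps$. The probability that some pair $S,T$ is not joined is thus at most $4^{n/L}e^{-b\delta n/2}=o(1)$.

By Lemma~\ref{lem:DFS}, \whp{} at least $(1-4\eps)M$ of the paths can be ordered cyclically so that each is joined to the next. The joining vertices are distinct and pairwise non-adjacent. Together with the subpaths between their neighbours, they form a hole of length at least $(1-4\eps)(1-2\eps)ML\ge(f(d)-8\eps)n$.
\end{proof}

To prescribe the length we use two nested connections, an idea similar to the one used by Alon, Krivelevich and Lubetzky~\cite{AKL} for ordinary cycles.

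\begin{proof}[Proof of Theorem~\ref{thm:lengths}]
Take $\eps,V_1,V_2,I$ as in the previous proof. By Proposition~\ref{prop:constant}, \whp{} $G[V_1]$ has an induced path $x_1\dots x_k$ with $k\ge(f(d)-2\eps)n$. Say that $y\in I$ \emph{sees} $(i,j)$, where $i<j$, if its neighbours on this path are exactly $x_i$ and~$x_j$. This has probability $\Omega(n^{-2})$. We call $j-i$ the \emph{span} of the pair.

Split $I$ into two halves, and expose the edges from the first half to the path, one vertex at a time. Each span in $[(1-2\eps)k,(1-\eps)k]$ belongs to at least $\eps k$ pairs. As long as fewer than half of these spans have been seen, each vertex sees a new one with probability $\Omega(1)$. So \whp{} we obtain $\Omega(n)$ seen pairs with distinct spans, all at least $(1-2\eps)k$.

Let $4\le\ell\le(1-2\eps)k$. Suppose that $y$ sees one of these pairs $(i,j)$, and that a vertex $y'$ of the second half sees $(i+r,j-\ell+4+r)$ for some $0\le r\le\ell-4$. Then
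$$y\,x_i\dots x_{i+r}\,y'\,x_{j-\ell+4+r}\dots x_j\,y$$
is a hole of length~$\ell$. As the spans are distinct, there are $\Omega(\ell n)$ different pairs that are suitable for~$y'$. The probability that the second half sees none of them is $e^{-\Omega(\ell)}$. The sum of these probabilities over $\ell\ge\omega$ is $o(1)$. Since $(1-2\eps)k\ge(f(d)-4\eps)n$ and $\eps$ was arbitrary, the theorem follows.
\end{proof}

\section{The young giant}\label{sec:young}

In this section, we treat the remaining case and complete the proof of Theorem~\ref{thm:main}.

\begin{prop}\label{prop:young}
There is a constant $c_*>0$ such that if $np=1+\theta$, where $\theta\to0$ and $\theta^3n\to\infty$, then $\ip(G)/(\theta^2n)$ and $\hole(G)/(\theta^2n)$ tend to $c_*$ in probability.
\end{prop}

We use three known facts about this range. First, \whp{} every component other than the largest has at most one cycle~\cite{L90}. Second, \whp{} every component has diameter $O(\theta^{-1}\log(\theta^3n))=o(\theta^2n)$, see~\cite{RW}. The third is the following description of the largest component. By a \emph{configuration multigraph} we mean the result of pairing given half-edges uniformly at random.

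\begin{theorem}[Ding, Kim, Lubetzky and Peres~\cite{DKLP}]\label{thm:DKLP}
Let $\theta$ be as above, and let $\mu<1$ satisfy $\mu e^{-\mu}=(1+\theta)e^{-1-\theta}$. Any property that holds \whp{} for the following random graph also holds \whp{} for the largest component of $G(n,p)$. Let $\Lambda$ be normal with mean $1+\theta-\mu$ and variance $1/(\theta n)$. Take $n$ independent Poisson$(\Lambda)$ variables, keep those that are at least $3$, and condition on their sum being even. Let the \emph{kernel} $\cK$ be a configuration multigraph with these degrees. Replace its edges by paths of independent $\mathrm{Geom}(1-\mu)$ lengths, and attach an independent Poisson$(\mu)$ Galton--Watson tree to every vertex.
\end{theorem}

Here $1-\mu\sim\theta$, and \whp{} $\Lambda\sim2\theta$. So \whp{} the kernel has $N\sim\frac43\theta^3n$ vertices and is \emph{almost cubic}, meaning that the number and the total degree of its vertices of degree other than $3$ are $o(N)$. We condition on such a degree sequence.

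Give each kernel edge the \emph{weight} $w_e$ equal to $\theta$ times its length. The weights can be coupled with exponential variables of mean $1$ so that the expected error per edge is $o(1)$. Also, \whp{} $\sum_ew_e^2=O(N)$, and then
\begin{equation}\label{eq:light}
\text{any $yN$ edges have total weight }O(\sqrt y\,N).
\end{equation}
For a weighted multigraph, let $\chi_K$ be the maximum of $w(H)-K\odd(H)$ over all edge sets $H$, where $\odd(H)$ counts the vertices of odd degree in~$H$.

\begin{lemma}\label{lem:cubic}
For each $K\ge1$ there is $b_K\ge1/4$ such that $\chi_K/N\to b_K$ in probability for all almost cubic configuration multigraphs on $N\to\infty$ vertices with independent weights as above.
\end{lemma}

\begin{proof}
Following Fisher~\cite{Fisher}, replace each vertex by a clique on its half-edges. Give the clique edges weight $2K$, and give each original edge $e$ the weight $2K-w_e$. Consider a heaviest matching among those whose set of unused original edges is~$H$. It leaves exactly one half-edge uncovered at each vertex of odd degree in $H$, and none elsewhere. So the maximum weight of a matching is $\chi_K+\sum_e(2K-w_e)$.

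Nguyen and Onak~\cite{NO} showed that in graphs with bounded degrees and weights, the maximum weight of a matching can be estimated to within any fixed fraction of the order from a bounded number of queries. In particular, its ratio to the order converges along every locally convergent sequence with bounded degrees and a fixed finite set of weights, and the limit depends only on the local limit. We may delete the $o(N)$ edges at vertices of degree above $3$, and round the weights to a finite set. This changes $\chi_K/N$ by an arbitrarily small amount. The resulting multigraphs converge locally in probability to the cubic tree with independent weights, so the limit $b_K$ exists.

The cycle space has dimension at least $N/2-o(N)$. A uniform element of it contains each edge that lies on a cycle with probability $1/2$. So some $H$ with $\odd(H)=0$ has at least $N/4-o(N)$ edges. It can be chosen before the weights are exposed, which gives $b_K\ge1/4$.
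\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:young}]
Let $b=\inf_Kb_K$ and $c_*=4b/3$. By the first two facts above, paths in the smaller components and in the attached trees have length $o(\theta^2n)$. A path in the subdivided kernel consists of a path of $\cK$ and parts of at most two more edges. Its weight is therefore at most $\chi_K+2K+2\max_ew_e$, which is \whp{} at most $(b_K+o(1))N$. This proves the upper bounds.

For the lower bound, take $1\gg\eps\gg\delta$. We first reserve some kernel edges. Repeat the following $\delta N$ times: pick a vertex of degree $3$ that meets no exposed edge, and expose the partner of one of its half-edges. Call an exposed edge \emph{clean} if its ends are two distinct vertices of degree $3$ that meet no other exposed edge. In each step, the probability of hitting a vertex already touched, or one of higher degree, is $O(\delta)$. So \whp{} all but $O(\delta^2N)$ exposed edges are clean.

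The remaining half-edges are paired uniformly, and each end of a clean edge has two of them. We generate this pairing as follows. First take a configuration multigraph $\cK'$ on the remaining half-edges of all other vertices, and choose its weights. Then insert the ends of the clean edges one at a time, taking the two ends of each edge consecutively. If there are currently $s$ edges, the new vertex subdivides each of them with probability $2/(2s+1)$, and otherwise forms a loop. When an edge is subdivided, one piece keeps its weight. All other edges receive fresh weights. This produces $\cK$ with the correct law. Whatever has happened before, an inserted vertex lands on a given edge of $\cK'$, or on one of its pieces, with probability at least $1/(2N)$.

Before the insertions, we choose paths in~$\cK'$. Only $O(\delta^2N)$ of its half-edges lie at vertices of degree other than~$3$. Regroup these into triples, with at most two left over. This gives an almost cubic configuration multigraph with the same edges and $(1-O(\delta))N$ vertices. By Lemma~\ref{lem:cubic} with $K=\delta^{-2}$, \whp{} it has an edge set $H$ with $w(H)\ge(b-O(\delta))N$ and $\odd(H)\le w(H)/K=O(\delta^2N)$. Remove from $H$ all edges at odd or regrouped vertices. What remains is a disjoint union of $O(\delta^2N)$ paths and cycles in $\cK'$, as \whp{} there are only $o(N)$ disjoint cycles.

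Let $L=\delta^{-3/2}$. After removing $O(\sqrt\delta N)$ more edges, we are left with $M\le N/L$ disjoint paths of $L$ edges each. By~\eqref{eq:light}, their total weight is at least $(b-\eps)N$, and $ML=\Omega(N)$. Orient these paths, and perform the insertions.

Say that a clean edge \emph{joins} $P$ to $P'$ if its first end lands on one of the last $\eps L$ edges of $P$, and its second end on one of the first $\eps L$ edges of~$P'$. Fix disjoint sets $S,T$ of $\eps M$ paths. Conditionally on the earlier insertions, each clean edge joins a path of $S$ to a path of $T$ with probability at least $(\eps^2ML/(2N))^2=\Omega(\eps^4)$. So the probability that some pair $S,T$ is not joined is at most
$$4^{\delta^{3/2}N}\exp(-\Omega(\eps^4\delta N))=o(1).$$

A kernel edge has length $1$ with probability $1-\mu=o(1)$, so \whp{} there are $o(N)$ such edges. Discard the $o(N)$ paths that, after the insertions, contain an end of one of them. Applying Lemma~\ref{lem:DFS} to the remaining paths, we obtain a cycle in $\cK$ that contains all but $O(\eps N)$ of the $ML$ path edges. By~\eqref{eq:light}, its weight is at least $(b-O(\sqrt\eps))N$. No kernel edge of length $1$ meets this cycle, so it is induced in the subdivided graph. Its length is at least $(b-O(\sqrt\eps))N/\theta=(c_*-O(\sqrt\eps))\theta^2n$.
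\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Corollary~\ref{cor:continuous}, $f$ is continuous and positive. Comparing Proposition~\ref{prop:constant} with~\eqref{eq:DGK} for large constant $d$ gives $f(d)\sim2\log d/d$.

Next, take any sequence of positive numbers $\theta_i\to0$. By Proposition~\ref{prop:constant}, we can choose $n_i$ growing so quickly that $\theta_i^3n_i\to\infty$ and that $\ip(G(n_i,(1+\theta_i)/n_i))/(f(1+\theta_i)n_i)\to1$ in probability. Proposition~\ref{prop:young} then gives $f(1+\theta_i)\sim c_*\theta_i^2$.

Finally, let $d=d(n)$ be as in the theorem. By passing to subsequences, we may assume that $d$ tends to~$1$, to a limit in $(1,\infty)$, or to infinity. In view of the properties of $f$ just proved, these cases follow from Proposition~\ref{prop:young}, Proposition~\ref{prop:constant} and~\eqref{eq:DGK}, respectively.
\end{proof}

\section{Concluding remarks}

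\begin{itemize}
\item Our proof does not evaluate $f(d)$ at any given $d>1$. Since $f$ is positive and tends to zero at both ends of $(1,\infty)$, it attains a maximum. It would be interesting to know which average degree gives the longest induced paths, and whether $f$ is unimodal.

\item All failure probabilities in the proof of Proposition~\ref{prop:constant} are exponentially small. So for fixed $d>1$ and $\eps>0$, both $\ip(G)$ and $\hole(G)$ equal $(f(d)\pm\eps)n$ with probability $1-e^{-\Omega(n)}$. Our arguments do not determine the order of their fluctuations.

\item The proof of Lemma~\ref{lem:merge} uses only local properties of the graph, and it can be carried out efficiently. The same is true of the connecting step once the reserved vertices are set aside. The part of the proof that gives no algorithm is the search for a near-optimal forest for~$\psi_K$.
\end{itemize}

\end{document}
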